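\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathcal Q}}
\def\U{{\mathcal U}}
\def\P{{\mathcal P}}
\def\K{{\mathcal K}}
\def\M{{\mathcal M}}
\def\A{{\mathcal A}}
\def\LL{{\mathcal L}}
\def\HH{{\mathcal H}}
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\endproof{\hfill$\square$\medskip}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\begin{document}
\title{\bf Periodic Constraints and the Density of Lyapunov Instability in Classical Mechanics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a Lagrangian system driven by frictionless constraints that move periodically. A motion made linearly stable in this way, such as the upright state of a vibrated pendulum, is generically Lyapunov stable if there is one free coordinate. We prove that, with two or more free coordinates, an arbitrarily small change of the periodic control makes it unstable. The hypothesis bears on the terms which are quadratic in the velocity of the constraint, and is verified for the double pendulum. The same argument shows that unstable equilibria are dense among all real-analytic Hamiltonians with $n\ge3$ degrees of freedom and indefinite Hessian, and among all time-periodic ones with at least two degrees of freedom. This is Arnold's instability conjecture in the sense of density. Neither integrability nor convexity is assumed.
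\end{abstract}

\section{Introduction}

An oscillating constraint can be used against an instability in two ways. The controller may know the initial state, and select a different oscillation for each state. This is the approach of Bressan and Rampazzo \cite{BR}. On a configuration space $\Q\times\U$ they prescribe the second component $u(t)$, and obtain stabilizing controls from the terms of the equations that are quadratic in $\dot u$.

Alternatively, one periodic signal is fixed once and for all, and is expected to confine every nearby motion. This is the experiment of Stephenson and Kapitza \cite{St,Ka}, whose appeal is that nothing has to be measured. It raises the following problem.

\medskip
\noindent{\it Suppose that a periodic movement of the constraints makes a motion of the system linearly stable. Do all nearby trajectories stay nearby forever, and does this property survive small errors in the periodic signal?}
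\medskip

For the simple pendulum with vibrating pivot the answer is generically positive, since invariant curves enclose the upright state \cite{Mo,BM}. A chain of pendulums can also be made to stand upside down \cite{Ac}, but this is a statement about the linearized equations. Invariant tori no longer separate the phase space, and trajectories might slip between them, as in \cite{Ar1}.

We show that the answer is negative as soon as $\dim\Q\ge2$. If the quadratic terms generate enough functions, the periodic controls which make the motion Lyapunov unstable are dense (Theorem \ref{main1}). The mechanism is left untouched: only the signal is changed. The result applies to the double pendulum with moving pivot studied in \cite{BR}.

Behind this problem lies a conjecture of Arnold \cite[Section 1.8]{Ar2}, see also \cite{FK}. It states that an elliptic equilibrium of a generic real-analytic Hamiltonian with $n\ge3$ degrees of freedom is unstable, unless the Hessian is definite. We prove that instability is dense in this class for every $n\ge3$, together with the time-periodic analogue (Theorem \ref{main2}).

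In the smooth category, with arbitrary perturbations allowed, density is due to Douady \cite{Do}. Kaloshin, Mather and Valdinoci \cite{KMV} treated generic convex resonant points of smooth maps in dimension four, relying on a theorem announced by Mather. The first analytic non-resonant examples are due to Fayad \cite{Fa}. The closest result is that of Fayad, Paradela, Saprykina and Seara \cite{FPSS}. For $n\ge5$ they prove density within the class of locally integrable analytic Hamiltonians. They also observe that an announced approximation theorem would then yield density for $n\ge5$. Our proof does not pass through integrable systems.

Two difficulties must be overcome. The first is {\bf geometric}: one needs a route from the equilibrium to a fixed distance. As in \cite{KMV}, we use a resonance that reaches the equilibrium. In higher dimension we superpose several resonances of very different orders, so that the route is always a two-dimensional hyperbolic cylinder.

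The second is {\bf analytical}. The separatrices of this cylinder are split by an amount which we cannot compute, and our perturbations must be far smaller than this amount. Hence we can use neither a Melnikov approximation, as in \cite{CL}, nor a transverse homoclinic cylinder, as in \cite{GT}. Moreover, the perturbations cannot be localized, so they alter the invariant curves on the cylinder in an uncontrolled way. The main new step is a comparison argument for Hamilton--Jacobi equations, Lemma \ref{three}, which is insensitive to this alteration.

The paper has three parts. Part I recalls the equations, states the results, and determines the variations of the period map produced by a change of the control. Part II is a general study of Hamiltonian systems: Section \ref{cyl} deals with diffusion along a cylinder, and Section \ref{res} with resonant equilibria. Part III contains the proofs of the main theorems and the examples.

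Several ideas are borrowed. The description of obstructions as invariant curves goes back to Moeckel \cite{Moe}; see also \cite{GT,GM}. The use of recurrence on the cylinder follows \cite{GT,GLS}, and the splitting potential is Eliasson's \cite{El}. The role of its extremal set, and the labelling of invariant curves by their area, come from Cheng and Yan \cite{CY}; see also \cite{Be}. The approximation of smooth families of perturbations by restricted ones is taken from \cite{BrT,GT}. Section \ref{var} is an infinite-dimensional relative of the universal controls of \cite{So}. Its Lie-algebraic step is close in spirit to \cite{BT}.

\part{Periodic constraints and their period maps}

\section{The equations of motion and the main results}

Let $\Q$ be a manifold of dimension $N$, and let $\U\subseteq\R^M$ be open. On $\Q\times\U$ we are given a potential $U(q,u)$ and a kinetic metric with blocks $G_1,G_{12},G_2$, all of class $C^\infty$. If $u(t)$ is imposed by frictionless constraints, the motion on $T^*\Q$ is governed by the Hamiltonian \cite[Section 4]{BR}
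\begin{equation}\label{ham}
H^u=H_0+p^\dagger K\dot u-\tfrac12\,\dot u^\dagger E\dot u,\qquad H_0=\tfrac12\,p^\dagger Ap+U.
\end{equation}
Here $A=(a^{ij})=G_1^{-1}$, $K=-AG_{12}$ and $E=(e_{\alpha\beta})=G_2-G_{12}^\dagger AG_{12}$. The derivatives $\partial e_{\alpha\beta}/\partial q^i$ form the {\it orthogonal curvature} of the foliation $\{u=\hbox{const}\}$.

We write $\T=\R/2\pi\Z$ and consider controls $u\in C^\infty(\T,\U)$. A $2\pi$-periodic motion $z(t)=(q(t),p(t))$ is {\it stable} if, for every $\ve>0$, all motions starting close enough to $z(0)$ stay within $\ve$ of $z(t)$ for $t\ge0$. Otherwise it is {\it unstable}. It is {\it nondegenerate} if $1$ is not a Floquet multiplier. In this case it has a unique continuation to nearby controls.

\begin{definition}\label{gen}
For fixed $u$, let ${\mathcal E}_u$ be the smallest vector space of functions of $q$ which contains $1$ and all the $e_{\alpha\beta}(\cdot,u)$, and is closed under the product
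$$\langle\psi_1:\psi_2\rangle\doteq a^{ij}\,\partial_i\psi_1\,\partial_j\psi_2 .$$
The curvature is {\em generating} at $(\bar q,\bar u)$ if $\bar q$ has a neighborhood $V$ such that ${\mathcal E}_u$ is dense in $C^\infty(V)$ for all $u$ near $\bar u$.
\end{definition}

\begin{thm}\label{main1}
Let $N\ge2$, and let $z=(q,p)$ be a nondegenerate periodic motion for a control $\bar u\in C^\infty(\T,\U)$. Assume that the curvature is generating at $(q(t_0),\bar u(t_0))$ for some $t_0$. Then every $C^\infty$ neighborhood of $\bar u$ contains a periodic control for which the continuation of $z$ is unstable.
\end{thm}

For the second result, fix $\rho>0$. Let ${\mathcal X}^{per}_N$ be the Banach space of bounded holomorphic functions $H(t,z)=O(|z|^2)$ on $\{|{\rm Im}\,t|<\rho\}\times\{z\in{\mathbb C}^{2N};\ |z|<\rho\}$ which are $2\pi$-periodic in $t$ and real for real arguments. Let ${\mathcal X}_n$ be the corresponding space of time-independent Hamiltonians with $n$ degrees of freedom.

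\begin{thm}\label{main2}
The Hamiltonians for which the origin is unstable are dense
\begin{itemize}
\item[(a)] in ${\mathcal X}^{per}_N$, for every $N\ge2$;
\item[(b)] in the open subset of ${\mathcal X}_n$ where $D^2H(0)$ is indefinite, for every $n\ge3$.
\end{itemize}
More precisely, each nonempty open subset of these sets contains some $H_*$ with the following property. For a suitable $m$, instability is residual among the Hamiltonians having the same Taylor polynomial of degree $m$ in $z$ as $H_*$.
\end{thm}

\begin{remark}{\rm By (b) and the Lagrange--Dirichlet theorem, for $n\ge3$ the interior of the set of stable Hamiltonians consists exactly of those with definite Hessian. We do not prove that instability is residual in the whole of the sets (a), (b), which is the strong form of Arnold's conjecture. Nor do we estimate the escape time.}
\end{remark}

\section{The quadratic term and the variations of the period map}\label{var}

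We keep the hypotheses of Theorem \ref{main1}, with the origin of time chosen so that $0<t_0<2\pi$. Let $\Phi_t$ be the flow of (\ref{ham}), and $f_u=\Phi_{2\pi}$. Fix a small closed ball ${\mathcal B}$ around $z(0)$ such that $\Phi_{t_0}({\mathcal B})\subset T^*V$ for all controls near $\bar u$. Only such controls are considered.

Let $v$ be smooth, with compact support in $]0,2\pi[$. Then $f_u^{-1}\circ f_{u+\ve v}$ agrees to first order with the time-$\ve$ flow of the Hamiltonian
\begin{equation}\label{Gv}
G_v=\int_0^{2\pi}\big(\partial_uH^u\cdot v+\partial_{\dot u}H^u\cdot\dot v\big)\circ\Phi_t\,dt=\int_0^{2\pi}v\cdot\big(E\ddot u+r_0\big)\circ\Phi_t\,dt,
\end{equation}
where $r_0$ depends only on $(q,p,u,\dot u)$. We call $u$ {\it full} if the functions $G_v+\hbox{const}$ are dense in $C^\infty({\mathcal B})$.

\begin{prop}\label{full}
{\rm (i)} Full controls are dense near $\bar u$.

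{\rm (ii)} Let $j_m(u)$ be the $m$-jet of $f_u$ at a given interior point of ${\mathcal B}$. Near a full control, $j_m$ is a submersion into the manifold of $m$-jets of symplectic maps, and full controls are dense in each of its level sets.
\end{prop}

{\bf Proof.} {\bf 1.} Fix $\ell\ge3$. Call a control {\it rough} if its derivative of order $\ell$ has bounded variation and, for each $\alpha$, there is a dense set of times at which this derivative jumps in the component $\alpha$ only. We first show that rough controls are full.

Let ${\mathcal V}$ be the closure of the set of functions $G_v+\hbox{const}$. Let ${\mathcal Y}$ be the space of smooth functions $\psi(q,p,u,\dot u,\ddot u)$ such that
$$\psi_t\doteq\psi\big(\Phi_t(\cdot),u(t),\dot u(t),\ddot u(t)\big)\in{\mathcal V}\qquad\hbox{for all }t\in\,]0,2\pi[\,.$$
By (\ref{Gv}), the components of $E\ddot u+r_0$ belong to ${\mathcal Y}$.

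Suppose that $\psi\in{\mathcal Y}$ involves no derivative of $u$ of order greater than $j$, where $j=1$ or $2$. The one-sided derivatives of $t\mapsto\psi_t$ of order $\ell-j$ lie in ${\mathcal V}$. They equal $(\partial\psi/\partial u^{(j)})_t\cdot u^{(\ell)}(t\pm)$ plus a term continuous in $t$. Taking their jumps, and using the density of the jump times, we find that $\partial\psi/\partial u_\alpha^{(j)}\in{\mathcal Y}$. In particular $e_{\alpha\beta}\in{\mathcal Y}$.

Next, let $\psi=\psi(q,p,u)\in{\mathcal Y}$. Its total time derivative
$$\{\psi,H_0\}+(\hbox{terms linear in }\dot u)-\tfrac12\,\dot u^\alpha\dot u^\beta\{\psi,e_{\alpha\beta}\}$$
is in ${\mathcal Y}$. Apply the previous rule twice, and note that ${\mathcal Y}$ is stable under multiplication by $\dot u^\alpha$. It follows that every coefficient of this polynomial in $\dot u$ is in ${\mathcal Y}$.

{\bf 2.} Freeze $u=u(t_0)$. In the Lie algebra generated by $1$, $H_0$ and the $e_{\alpha\beta}$, take the ideal generated by $1$ and the $e_{\alpha\beta}$. Let ${\mathfrak g}$ be its closure in $C^\infty(T^*V)$. By step 1, ${\mathfrak g}\circ\Phi_{t_0}\subseteq{\mathcal V}$.

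Since $\{\psi_1,\{\psi_2,H_0\}\}=\langle\psi_1:\psi_2\rangle$ for functions of $q$, Definition \ref{gen} gives $C^\infty(V)\subset{\mathfrak g}$. For $f,h\in C^\infty(V)$ and $F\in{\mathfrak g}$ we then have
$$f\,\{h,\{h,F\}\}=\{f,\{h,F\}\}-\{fe^{-h},\{e^h,F\}\}\in{\mathfrak g}.$$
Let $F$ be the $(j+2)$-fold bracket of $W\in C^\infty(V)$ with $H_0$. It is a polynomial in $p$ with leading part $\pm\nabla^{j+2}W(Ap,\dots,Ap)$. At any given $q$, the leading part of $\{h,\{h,F\}\}$ can thus be made an arbitrary form of degree $j$. By partitions of unity and induction on $j$, ${\mathfrak g}$ contains all polynomials in $p$. Hence ${\mathfrak g}=C^\infty(T^*V)$, and $u$ is full.

{\bf 3.} Fullness is a countable intersection of conditions of the form ``a given function is within $\ve$ of some $G_v+\hbox{const}$ in $C^k({\mathcal B})$''. Each of them is $C^1$-open in $u$, and holds for rough controls. A smooth control can be approximated in $C^{\ell-1}$ by a rough one, and the latter by smooth ones. Since $\ell$ is arbitrary, each condition is dense in $C^\infty$. Baire's theorem gives (i).

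At a full control the differential of $j_m$ is onto. Hence one can retract a $C^1$ neighborhood of any nearby control onto its level set, by adding linear combinations of finitely many fixed smooth functions. This retraction preserves both smoothness and roughness. The argument for (i) can therefore be repeated inside the level set.
\endproof

\part{Resonances and diffusion}

In this part, ``smooth'', ``small'' and ``close'' refer to the $C^r$ norm. The integer $r$ is large and depends only on the dimension. It may drop by a bounded amount in each of our finitely many constructions.

\section{Diffusion along a cylinder}\label{cyl}

Both main theorems concern restricted classes of perturbations. The property of these classes that we need is the following.

\begin{definition}\label{rich}
Let $\P$ be a Baire space, and $\varpi\mapsto H_\varpi$ a continuous family of smooth Hamiltonians on a compact domain $D$. The family is {\em rich} if the following holds for all $\varpi$ in a dense subset of $\P$. Given $G_1,\dots,G_m\in C^\infty(D)$, there are continuous maps $a\mapsto\varpi(a)$, defined near $0\in\R^m$, such that $\varpi(0)=\varpi$, the function $H_{\varpi(a)}$ is smooth jointly in $a$ and in the point of $D$, and its derivatives $\partial/\partial a_i$ at $a=0$ are as close as we wish to the $G_i$.
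\end{definition}

\subsection{The cylinder and its invariant tori}

Fix constants $b,c,g,\beta$ with $bg>0$ and $c\ne0$. We study
\begin{equation}\label{model}
H=\Omega J+\mu\Big(\tfrac12\,cJ^2+\tfrac12\,b\,(y+\beta J)^2+g\cos\vp+R(t,\theta,J,\vp,y)\Big),\qquad\|R\|_{C^r}<\delta,
\end{equation}
with Poincar\'e--Cartan form $\lambda=J\,d\theta+y\,d\vp-H\,dt$. Here $\Omega\in\R$ and $0<\mu\le1$. The domain $D$ is given by $(t,\theta,\vp)\in\T^3$, $|J|\le6$, and a bound on $y$ large enough to include the separatrices. We cut off $R$ in the region $|J|\ge5$.

For small $\delta$, the classical facts below apply. One can choose $\delta$ independently of $\Omega$ and $\mu$. Indeed, the flow at time $2\pi\lceil1/\mu\rceil$ is $O(\delta)$-close to the one with $R=0$, and the latter maps range in a compact family.

\medskip
{\bf (F1)} {\it Normal hyperbolicity} \cite{Fe,HPS}. The cylinder $\{\vp=0,\ y=-\beta J\}$ persists as a three-dimensional invariant manifold $\Lambda$. It contains every orbit that remains in a fixed neighborhood of it. Its unstable and stable manifolds $W^u,W^s$ are hypersurfaces, fibered by curves $W^u(x),W^s(x)$, $x\in\Lambda$, on which $t$ is constant. The projections $\pi^u,\pi^s$ onto $\Lambda$ commute with the flow. These objects are smooth and close to the unperturbed ones. They depend smoothly on parameters, and their first variation is a continuous linear function of the first variation of $H$.

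We also use the inclination lemma (see \cite{GLS}). If a curve in $\{t=\hbox{const}\}$ crosses $W^s$ transversally at $z$, its forward images contain arcs approaching the local unstable fibers of the images of $\pi^sz$.

{\bf (F2)} {\it Moser's twist theorem} \cite{Mo,Her}. Near each level $J=\hbox{const}$, $\Lambda$ contains a smooth invariant two-torus on which the flow is minimal. We call these {\it KAM tori}. Let $\A\subset\Lambda$ be the compact invariant region between two of them, close to $J=\pm4$. The flow on $\A$ preserves a smooth volume, so recurrent points are dense.

{\bf (F3)} {\it Birkhoff's theorem} \cite{Her}. Consider an area-preserving twist map of a closed annulus. Let an invariant, relatively open sub-annulus contain one boundary circle and not meet the other. Then its frontier is the graph of a Lipschitz function, with a Lipschitz constant that is locally uniform in the map. In particular, every essential invariant Jordan curve is such a graph.

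\medskip
By an {\it invariant torus} we mean the orbit of an essential invariant Jordan curve of the period map of $\A\cap\{t=0\}$.

Let $C\subseteq D$ be closed, and forward invariant for as long as orbits remain in $D$. We define
\begin{equation}\label{K}
\K(C)\doteq\hbox{closure of the interior of }\ \{x\in\A\,;\ W^u_{loc}(x)\subseteq C\}.
\end{equation}
The set in braces is closed and forward invariant. Since the volume is preserved, $\K(C)$ is invariant in both directions of time.

\begin{thm}\label{diff}
Consider a rich family of Hamiltonians {\rm(\ref{model})}, with $\delta$ small. For $\varpi$ in a residual subset of $\P$, and every $C$ as above, the following holds. If $\K(C)$ contains one KAM torus in the region $|J|<2$, then it contains all the KAM tori of this region.
\end{thm}

No lower bound on the splitting of the separatrices is assumed.

\subsection{The splitting potential}

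Let ${\mathcal S}$ be the section $\{\vp=\pi\}$, near the separatrix on which $\dot\vp>0$. It has coordinates $(t,\theta,J,H)$, and $\lambda=J\,d\theta-H\,dt$ on it. The first intersections of $W^u$ and $W^s$ with ${\mathcal S}$ are graphs
$$H=h^u(t,\theta,J),\qquad H=h^s(t,\theta,J),\qquad h^{u},h^s=\Omega J+\mu\big(\tfrac12cJ^2+g+O(\delta)\big).$$
Their {\it characteristics} are the orbits of the time-periodic Hamiltonians $h^u$, $h^s$.

The fibers of $W^u$ contract in backward time, while $d\lambda$ is invariant. Hence they lie in the kernel of $d\lambda$ on $W^u$, and $\lambda-(\pi^u)^*\lambda$ is closed. This form vanishes on $\Lambda$, so it is exact. The same holds for $W^s$. Thus $\pi^u$ and $\pi^s$ map the two graphs diffeomorphically to $\Lambda$, and carry characteristics to orbits. Moreover, the map
$$\Psi\doteq(\pi^s)^{-1}\circ\pi^u:\ {\rm graph}\,h^u\to{\rm graph}\,h^s$$
has the property that $\Psi^*\lambda-\lambda$ is exact.

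An invariant torus lifts to two tori $\Sigma^u\subset{\rm graph}\,h^u$ and $\Sigma^s=\Psi(\Sigma^u)$. By (F3), applied to the flows of $h^u$ and $h^s$, they are Lipschitz graphs over $(t,\theta)$. The form $\lambda$ is closed on them, with the same periods. They are therefore given by $J=\partial_\theta S^u$ and $J=\partial_\theta S^s$, where $S^u,S^s$ are of class $C^{1,1}$ and
\begin{equation}\label{HJ}
\partial_tS^{\iota}+h^{\iota}(t,\theta,\partial_\theta S^{\iota})=0,\qquad S^{\iota}={\sf A}\theta-{\sf E}t+\hbox{periodic},\qquad\iota=u,s.
\end{equation}
The constants ${\sf A},{\sf E}$ are the same for both. We set
$$L\doteq S^u-S^s\in C^{1,1}(\T^2),\qquad\M\doteq\{L=\max L\}.$$
By a {\it characteristic of $S^u$} we mean the projection to $\T^2$ of a characteristic lying in $\Sigma^u$.

\subsection{Generic properties}

\begin{lma}\label{kick}
For every smooth $\chi(t,\theta,J)$ there is a smooth $G$ such that, for the family $H+aG$ and in the region $|J|\le3$, the function $h^u$ does not depend on $a$, while $\partial_a\Psi=X_\chi\circ\Psi$ at $a=0$. Here $X_\chi$ is the Hamiltonian vector field of $\chi$ on $({\mathcal S},d\lambda)$.
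\end{lma}

{\bf Proof.} Use flow-box coordinates $(z,\tau)$, where $z\in{\mathcal S}$ and $\tau$ is the time elapsed since the crossing. Take $G=\pm\chi(z)\zeta(\tau)$, with $\int\zeta=1$, cut off so as to be supported near the separatrix and in $5\pi/4<\vp<3\pi/2$. This affects neither $\Lambda$, nor $W^u$ before ${\mathcal S}$, nor $W^s$ after the box. To first order, the passage through the box is modified by the Hamiltonian flow of $a\int G\,d\tau=\pm a\chi$. The claim follows with the appropriate sign.
\endproof

\begin{lma}\label{KS}
For $\varpi$ in a residual set, the following holds in the region $|J|\le3$.
\begin{itemize}
\item[(G1)] Zero is a regular value of $h^u-h^s$.
\item[(G2)] The function $h^u-h^s$ does not vanish on any arc of a characteristic of $h^u$.
\item[(G3)] Every invariant torus has irrational rotation number.
\end{itemize}
\end{lma}

{\bf Proof.} In Lemma \ref{kick}, $\pm\partial_ah^s$ is the derivative of $\chi$ along the characteristics of $h^s$. Its $3$-jet at a given point is thus arbitrary. Let $\Theta\in\R^4$ consist of $h^u-h^s$ and its first three derivatives along the characteristics of $h^u$. By compactness, finitely many functions $G_i$ make $\partial_a\Theta$ surjective at every point $(t,\theta,J)$.

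This property survives the approximation in Definition \ref{rich}. By parametric transversality, for almost every small $a$ condition (G1) holds and $\Theta$ has no zeros. These conditions are open, and imply (G2).

Any function $G$ on $\Lambda$ can be extended so that its Hamiltonian vector field is tangent to $\Lambda$, because the slices $\Lambda\cap\{t=\hbox{const}\}$ are symplectic. Then $\Lambda$ is invariant for $H+aG$, and the Hamiltonian of the flow on $\Lambda$ changes by $aG$. The flows on $\Lambda$ hence form a rich family.

The two steps of the Kupka--Smale argument \cite{Ro} now apply. Bump functions along an orbit of minimal period $k$ make $f_a^k(x)-x$ submersive in $a$, where $f_a$ is the period map. A bump function along an orbit in a saddle connection gives a nonzero Melnikov integral. Both properties survive approximation. So, generically, the periodic orbits are nondegenerate and there are no saddle connections. On an invariant Lipschitz graph with rational rotation number, nondegenerate periodic points are hyperbolic, and the arcs between them are saddle connections. This gives (G3).
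\endproof

\begin{lma}\label{three}
For $\varpi$ in a residual set, no invariant torus in $|J|\le2$ has the following property.
\begin{itemize}
\item[$(*)$] There are three disjoint closed discs $O_0,O_1,O_2\subset\T^2$ and $T>0$ such that every characteristic of $S^u$ of duration $T$ meets each of the sets $\M\cap O_i$.
\end{itemize}
\end{lma}

{\bf Proof.} It suffices to treat countably many choices of discs and of $T$. Fix one. By (F3) and Ascoli's theorem, the parameters admitting such a torus form a closed set. Suppose that it has an interior point $\varpi$, which we may take as in Definition \ref{rich}.

For $i=1,2$, choose $\chi_i\in C^\infty(\T^2)$ equal to $1$ on $O_i$ and to $0$ on the other two discs. Put $\chi_a=a_1\chi_1+a_2\chi_2$ and $a_0=0$, so that $\chi_a=a_i$ on $O_i$. Let $V_a$ be the map of ${\mathcal S}$ which adds $d\chi_a$ to the covector $J\,d\theta-H\,dt$. Fix $\ve>0$. By Lemma \ref{kick} and richness, there is a family $\varpi(a)$, $a\in\R^2$, for which
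\begin{equation}\label{small}
\|\partial_ah^u_a\|_{C^1}+\|\partial_a\widetilde\Psi_a\|_{C^1}<\ve\quad\hbox{for small }|a|,\qquad\widetilde\Psi_a\doteq V_a\circ\Psi_a.
\end{equation}
Write $\widetilde\Psi_a^*\lambda-\lambda=d\sigma_a$, with $\sigma_a$ vanishing at a fixed point. Then $\partial_a\sigma_a=O(\ve)$.

For each small $a$ select a torus satisfying $(*)$. No regularity in $a$ is required of this selection. Put $S_a=S^u$ and $\widetilde S_a=S^s+\chi_a$. The map $\widetilde\Psi_a$ carries the graph of $dS_a$ to the graph of $d\widetilde S_a$. Regarding $S_a,\widetilde S_a$ as functions on the lifts of these graphs, we fix the additive constants so that
\begin{equation}\label{norm}
\widetilde S_a\circ\widetilde\Psi_a=S_a+\sigma_a,\qquad L_a=S_a-\widetilde S_a+\chi_a.
\end{equation}

We now compare two values $a,a'$. Set
$$\eta\doteq\ve|a-a'|+|{\sf A}_a-{\sf A}_{a'}|.$$
The constants in $O(\eta)$ will not depend on $\ve$. Let $\Delta$ and $\widetilde\Delta$ be the periodic parts of $S_a-S_{a'}$ and $\widetilde S_a-\widetilde S_{a'}$.

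At a maximum point of $\Delta$ we have $\partial_\theta S_a-\partial_\theta S_{a'}={\sf A}_a-{\sf A}_{a'}$. By (\ref{HJ}) and (\ref{small}) it follows that ${\sf E}_a-{\sf E}_{a'}=O(\eta)$. The two characteristics issuing from this point, in the space $(t,\theta,J)$, stay $O(\eta)$-close for time $T$. Since the graphs are uniformly Lipschitz, $\nabla\Delta=O(\eta)$ along them. Therefore
\begin{equation}\label{c1}
\Delta\ge\max\Delta-O(\eta)\quad\hbox{along a characteristic of $S_{a'}$ of duration $T$.}
\end{equation}
Over a maximum point of $\widetilde\Delta$, the graphs of $d\widetilde S_a$ and $d\widetilde S_{a'}$ have points which are $O(\eta)$-close. So are their preimages under $\widetilde\Psi_a$ and $\widetilde\Psi_{a'}$. Subtracting the two instances of the first identity in (\ref{norm}), we obtain
\begin{equation}\label{c2}
\max\widetilde\Delta\le\max\Delta+O(\eta).
\end{equation}

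By $(*)$, the characteristic in (\ref{c1}) contains a maximum point $x_i\in O_i$ of $L_{a'}$. Hence
$$\max L_a\ge L_{a'}(x_i)+\Delta(x_i)-\widetilde\Delta(x_i)+a_i-a_i'\ge\max L_{a'}+a_i-a_i'-O(\eta).$$
Exchanging $a$ and $a'$ gives
$$\max L_a-\max L_{a'}=a_i-a_i'+O(\eta),\qquad i=0,1,2.$$
Since $a_0=a_0'=0$, this yields $|a-a'|=O(\eta)$. For small $\ve$ we conclude that
$$|a-a'|\le\hbox{const}\cdot|{\sf A}_a-{\sf A}_{a'}|.$$
A disc in $\R^2$ would thus be a Lipschitz image of a subset of $\R$, which is impossible.
\endproof

\subsection{Proof of Theorem \ref{diff}}

Let $\varpi$ satisfy the conclusions of Lemmas \ref{KS} and \ref{three}, and write $\K=\K(C)$. Let $\K^u\subset{\rm graph}\,h^u$ and $\K^s\subset{\rm graph}\,h^s$ be its preimages under $\pi^u$ and $\pi^s$. Let $\Gamma$ be the intersection of the two graphs in $|J|<3$. By (G1) it is a surface.

\medskip
{\bf 1.} {\it If a characteristic of $h^u$ crosses $\Gamma$ transversally at $z\in\K^u$, then $z\in\K^s$.}

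Transversality means that $d\lambda$ is nondegenerate on $\Gamma$ at $z$. So the characteristics of $h^s$ are also transverse to $\Gamma$ near $z$. The interior of $\K^u$ is a union of characteristics, and is dense in $\K^u$. Near $z$, it therefore meets $\Gamma$ in a relatively open set $\Gamma'$ which accumulates at $z$.

Take $z'\in\Gamma'$ with $x=\pi^sz'$ recurrent. Such points are dense in $\Gamma'$. The set $C$ contains a neighborhood of $z'$ in $W^u$, and hence a curve transverse to $W^s$. By the inclination lemma, $W^u_{loc}(x)\subseteq C$. By closedness and forward invariance, this holds on the whole forward orbit of $\pi^s\Gamma'$, which sweeps out an open set. Thus $\pi^s\Gamma'\subseteq\K$, and $z\in\K^s$.

\medskip
{\bf 2.} {\it A barrier.} Suppose that $\K$ contains a KAM torus ${\mathcal T}_1$ but not another one ${\mathcal T}_2$. By minimality, $\K\cap{\mathcal T}_2=\emptyset$. We assume that ${\mathcal T}_2$ lies above ${\mathcal T}_1$; the other case is symmetric.

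Work in the closed annulus of $\{t=0\}$ between the two tori. Take the component of $\K$ in this annulus which contains the lower boundary. Then take the component of its complement which contains the upper boundary. By (F3), the frontier of the latter generates an invariant torus ${\mathcal T}\subseteq\K$. By construction,
\begin{equation}\label{barrier}
\hbox{no continuum in $\K$, lying on or above ${\mathcal T}$, joins ${\mathcal T}$ to a point strictly above ${\mathcal T}$.}
\end{equation}
We use this only for continua on which $t$ has a continuous lift, so that the flow carries them to $\{t=0\}$. We shall prove that ${\mathcal T}$ has the property $(*)$.

\medskip
{\bf 3.} {\it Sign changes.} For $x\in\T^2$, let $z(x)\in\Sigma^u$ be the point over $x$, and let $w(x)$ be the value of $h^u-h^s$ there. By (\ref{HJ}),
\begin{equation}\label{w}
w=-\partial_tL-\kappa\,\partial_\theta L
\end{equation}
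for a continuous function $\kappa$. Consider the closed set
$$Z\doteq\{x\,;\ w(x)=0,\ z(x)\in\K^s\}.$$

If $w$ takes both signs on an arc of a characteristic of $S^u$, then this arc meets $Z$. Indeed, $\Sigma^u\subseteq\K^u$, so the arc lifts to a limit of characteristic arcs interior to $\K^u$. By Sard's theorem these can be chosen transverse to $\Gamma$. They cross $\Gamma$, and step 1 applies.

Hence, in a flow box disjoint from $Z$, each characteristic arc has $w\ge0$ throughout or $w\le0$ throughout. By (G2) exactly one alternative holds, and it is the same for nearby arcs. This defines a locally constant sign on $\T^2\setminus Z$. Let $\widetilde w$ be this sign times $\min\{1,{\rm dist}(\cdot,Z)\}$. Then $\widetilde w$ is continuous, vanishes exactly on $Z$, and has the sign of $w$ wherever $w\ne0$.

\medskip
{\bf 4.} {\it All components of the lift of $\M$ to $\R^2$ are unbounded.}

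Otherwise some bounded open set meets $\M$, while $L<\max L$ on its boundary. The critical values of a $C^{1,1}$ function of two variables have measure zero \cite{Ba}. A regular level slightly below the maximum thus contains a $C^1$ Jordan curve. Along it $\nabla L$ is normal and nonzero, so it has winding number one.

By (\ref{w}), the field $(w,\partial_\theta L)$ has nonzero winding number on this curve. So does $(\widetilde w,\partial_\theta L)$, since the linear homotopy between them does not vanish. For a small $\sigma_0>0$, the equations
$$\widetilde w(x)=0,\qquad\partial_\theta L(x)=\sigma,\qquad0\le\sigma\le\sigma_0,$$
have no solution on the curve, and have nonzero degree inside it. By the continuation principle of Leray and Schauder \cite{LS}, a continuum of solutions joins $\sigma=0$ to $\sigma=\sigma_0$. The corresponding points $z(x)$ belong to $\K^s$, and lie at height $\sigma$ above $\Sigma^s$. Their image under $\pi^s$ contradicts (\ref{barrier}).

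\medskip
{\bf 5.} {\it Conclusion.} On $\M$ we have $w=0$. By (G2), $\M$ contains no arc of a characteristic.

By (G3), the flow of the characteristics of $S^u$ has an irrational rotation number $\varrho$. Poincar\'e's semiconjugacy gives a continuous first integral $\xi:\R^2\to\R$, nondecreasing in $\theta$, with
$$\xi(t,\theta+2\pi)=\xi(t,\theta)+2\pi,\qquad\xi(t+2\pi,\theta)=\xi(t,\theta)-2\pi\varrho.$$
Each level of $\xi$ is a single characteristic, except for countably many strips. The width of each strip tends to zero as $|t|\to\infty$.

Let $X$ be a component of the lift of $\M$. If $\xi$ were constant on $X$, we could take subcontinua of $X$ with diameter between $1$ and $2$ going to infinity. Modulo periods, a subsequence would converge to an arc of a characteristic contained in $\M$, which is excluded. So $\xi(X)$ contains an interval. Consequently, uncountably many points $x\in X$ lie on levels consisting of a single characteristic.

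Let $O$ be a closed disc around such a point. The component of $X\cap O$ through $x$ reaches $\partial O$, and is not an arc of a characteristic. Its image under $\xi$ therefore contains an open interval. Every characteristic whose value of $\xi$ lies in this interval meets $X\cap O$. Since the rotation by $2\pi\varrho$ is minimal, there is $T$ such that, on $\T^2$, every characteristic of duration $T$ meets $\M\cap O$.

Choosing three such points, distinct in $\T^2$, we obtain $(*)$. This contradicts Lemma \ref{three}.
\endproof

\section{Resonant equilibria}\label{res}

We treat the autonomous and the periodic cases together, with $n=N+1\ge3$ and $d=N-1$. In the first case $\HH=H$, and there are $n$ oscillators. In the second, $\HH=I_n+H(\vartheta_n,z)$ and there are $N$ oscillators; the level $\{\HH=0\}$ is then the extended phase space.

Assume that the eigenvalues are simple and imaginary, or that the multipliers are simple and of modulus one. After a linear (Floquet) transformation, in action-angle variables $(I,\vartheta)$ we have $\HH=\omega\cdot I+O(|z|^3)$. Set
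$$\Pi=\omega^\perp\subset\R^n,\qquad\LL=\Pi\cap\Z^n.$$
Let $\Pi_+\subset\Pi$ be the open cone where all oscillators have positive action. It is nonempty in the periodic case, and also in the autonomous case if the Hessian is indefinite.

The {\it order} of $k\in\Pi$ is the sum of $|k_i|$ over the oscillators. It is a norm on $\Pi$. The Birkhoff normal form contains only harmonics $e^{ik\cdot\vartheta}$ with $k\in\LL$, and only in degrees at least equal to the order of $k$. If $\LL$ has no nonzero element of order $\le4$, the quartic part of the normal form is a quadratic form $\frac12B(I,I)$.

\subsection{Graded resonances}

\begin{definition}\label{graded}
The equilibrium has a {\em graded resonance} if the following holds.
\begin{itemize}
\item[(R1)] $\LL$ has a basis $k_1,\dots,k_d$. Let $\LL_l$ be the lattice spanned by $k_1,\dots,k_l$, and let $2\nu_l$ be the least order in $\LL_l\setminus\LL_{l-1}$. This order is attained only by vectors whose coordinate along $k_l$ is $\pm1$. Moreover $2<\nu_1<\dots<\nu_d$, and $\nu_d\ge C_N\,\nu_{d-1}$ if $d>1$.
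\item[(R2)] $B$ is nondegenerate on $\Pi$ and on the span of each $\LL_l$. Some $I_*\in\Pi_+$ is $B$-orthogonal to $\LL$.
\item[(R3)] Put $\vp_l=k_l\cdot\vartheta$. Let $P_l$ be the sum of the terms of degree $2\nu_l$ of the normal form with harmonics in $\LL_l\setminus\LL_{l-1}$. Let $B_l$ be the Gram matrix of $k_1,\dots,k_l$ for $B$, and $b_l=\det B_l/\det B_{l-1}$, with $\det B_0=1$. There are angles $\vp^*$ such that, at $(I_*,\vp^*)$,
$$\frac{\partial P_l}{\partial\vp_l}=0,\qquad b_l\,\kappa_l<0,\quad\hbox{where }\ \kappa_l\doteq\frac{\partial^2P_l}{\partial\vp_l^2},\qquad l=1,\dots,d.$$
\end{itemize}
Here $C_N$ is a large constant, depending only on $N$, fixed in the proof of Theorem \ref{unst}.
\end{definition}

\begin{lma}\label{dense}
Let $\Pi_+\ne\emptyset$. Conditions {\rm(R1)} and {\rm(R2)} can be achieved by an arbitrarily small change of the terms of degree $2$ and $4$. Then {\rm(R3)} can be achieved by an arbitrarily small change of the terms of degree between $5$ and $2\nu_d$.
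\end{lma}

{\bf Proof.} First remove the resonances of order $\le4$, and make $B$ nondegenerate on $\Pi$. Write $\omega=\omega_n(\omega',1)$, and identify $\Pi$ with $\R^N$ by the first $N$ coordinates. The flags of subspaces having the properties in (R2) form a nonempty open set. We choose a rational one, spanned by the initial segments of a basis $v_1,\dots,v_N$ of $\Z^N$. Its properties persist under small changes of $\omega$.

Take a rapidly increasing sequence of large primes $n_1,\dots,n_d$. Move $\omega'$ slightly, so that $v_l\cdot\omega'=m_l/n_l$ in lowest terms for $l\le d$, while $v_N\cdot\omega'$ is irrational. Then $\LL$ has the basis $k_l=(n_lv_l,-m_l)$.

Let $\delta_l$ be the distance, in the order norm, from $k_l$ to the span of $\LL_{l-1}$. It is at least a fixed multiple of $n_l$. Some vector of $k_l+\LL_{l-1}$ has order at most $\delta_l+O(n_{l-1})$. On the other hand, the vectors of $jk_l+\LL_{l-1}$ have order at least $|j|\delta_l$. This gives (R1).

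By (R1), $P_l={\rm Re}\,\big(c_l(I,\vp_1,\dots,\vp_{l-1})\,e^{i\vp_l}\big)$. Suppose that $\vp_1^*,\dots,\vp_{l-1}^*$ have been chosen. Adding a small resonant term of degree $2\nu_l$, we make $c_l\ne0$ at the point considered. This does not alter the normal form in lower degrees. Now $P_l$ has two critical points in $\vp_l$, with opposite second derivatives, and one of them satisfies (R3).
\endproof

\subsection{The instability theorem}

\begin{thm}\label{unst}
Let $H_\varpi$, $\varpi\in\P$, be a continuous family of $C^\infty$ Hamiltonians, autonomous or periodic, on a ball around $z=0$. Assume that they have a graded resonance, and share their Taylor polynomial of degree $2\nu_d$. Assume also that the family is rich on every compact set which avoids $z=0$. Then the origin is unstable for all $\varpi$ in a residual subset of $\P$.
\end{thm}

{\bf Proof.} The conclusion is local in $\P$. We may thus assume uniform bounds on as many derivatives as needed, so that all estimates below are uniform in $\varpi$.

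\medskip
{\bf 1.} {\it Reduction to the level $\HH=0$.} Put $\HH$ in normal form up to degree $2\nu_d$. The transformation does not depend on $\varpi$. Complete $k_1,\dots,k_d$ to a basis of $\Z^n$ by vectors $k_N,k_n$. Introduce the symplectic coordinates
$$\vp_l=k_l\cdot\vartheta,\quad\theta=k_N\cdot\vartheta,\quad t=k_n\cdot\vartheta,\qquad I=\sum_{l\le d}y_lk_l+Jk_N+J'k_n.$$
Changing the completion and dividing $\HH$ by a positive constant, we can assume $\omega\cdot k_n=1$. Then $\omega\cdot I=\alpha J+J'$ for some $\alpha$, and $Y=(y_1,\dots,y_d,J)$ are coordinates on $\Pi$. By (R2), $I_*$ is not in the span of $\LL$. Changing the sign of $k_N$ if necessary, we normalize $I_*$ so that it has $J=1$.

We work where $Y=s\widehat Y$, with $\widehat Y$ near $I_*$ and $s\to0$. There the level $\HH=0$ is a graph $J'=-F$. Its orbits are those of the Hamiltonian $F$, with $t$ as time. Let $F^{(l)}$ be obtained in the same way from the truncated normal form, keeping only the harmonics in $\LL_l$. Put $\ve_l=s^{\nu_l}$. Then, with all the required derivatives in $\widehat Y$ and in the angles,
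\begin{equation}\label{exp}
\begin{array}{c}
F^{(0)}=\alpha J+s^2\big(\tfrac12B(\widehat Y,\widehat Y)+o(1)\big),\\[1ex]
F^{(l)}-F^{(l-1)}=\ve_l\big(P_l(\widehat Y,\vp)+o(1)\big),\qquad F-F^{(d)}=o(\ve_d).
\end{array}
\end{equation}
The only angles on which $F^{(l)}$ depends are $\vp_1,\dots,\vp_l$.

\medskip
{\bf 2.} {\it The first $d-1$ resonances.} This step is void if $N=2$. Write $\bar F=F^{(d-1)}$. Since $w=(J,y_d)$ is conserved by $\bar F$, we regard it as a parameter. For $l<d$, the equations
$$s^{-1}\,\partial\bar F/\partial y_l=0,\qquad\ve_l^{-1}\,\partial\bar F/\partial\vp_l=0$$
converge to $B(\widehat Y,k_l)=0$ and $\partial P_l/\partial\vp_l=0$. By (R2) and (R3), the limit system has an invertible block-triangular Jacobian at $(I_*,\vp^*)$. We obtain equilibria $(\bar\vp(w),\bar y(w))\in\T^{d-1}\times\R^{d-1}$. Here $\bar\vp$ and $\bar y/s$ converge smoothly as functions of $w/s$.

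We claim that these equilibria are hyperbolic. With subscripts denoting derivatives in the first $d-1$ pairs of variables, the eigenvalues $\sigma$ solve
$$\det\Big[(\sigma+\bar F_{\vp y})\,\bar F_{yy}^{-1}\,(\sigma-\bar F_{y\vp})+\bar F_{\vp\vp}\Big]=0.$$
As $s\to0$ and $\widehat Y\to I_*$, (\ref{exp}) gives
$$\bar F_{yy}\to B_{d-1},\quad\bar F_{y\vp_i}=O(\ve_i/s),\quad\bar F_{\vp_i\vp_j}=O(\ve_{\max(i,j)}),\quad\bar F_{\vp_i\vp_i}=\ve_i(\kappa_i+o(1)).$$
Fix $l<d$ and put $\sigma=\sqrt{\ve_l}\,\zeta$. Divide row $i$ and column $i$ by $\sqrt{\ve_{\min(i,l)}}$. Since $\sqrt{\ve_i}/s\to0$, the matrix converges to a block-diagonal one. The first block is ${\rm diag}(\kappa_1,\dots,\kappa_{l-1})$. The second is $\zeta^2$ times the corner of $B_{d-1}^{-1}$ with indices $\ge l$, with $\kappa_l$ added to its first entry.

By Jacobi's identity for minors of an inverse, the limit determinant is a nonzero multiple of $\zeta^{2(d-1-l)}(\zeta^2+b_l\kappa_l)$. Hence there are eigenvalues
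$$\pm\sqrt{\ve_l}\,\big(\sqrt{-b_l\kappa_l}+o(1)\big),\qquad l=1,\dots,d-1.$$
These account for the whole spectrum, and the claim follows.

We now center the equilibria. Put $\psi_l=\vp_l-\bar\vp_l(w)$ and $\eta_l=y_l-\bar y_l(w)$ for $l<d$, and $\xi=(\psi,\eta)$. Replace the angles $(\theta,\vp_d)$ by
$$x=(\theta,\vp_d)-(\bar y+\eta)\cdot\partial_w\bar\vp+\psi\cdot\partial_w\bar y.$$
Up to an exact form, the Poincar\'e--Cartan form is $w\,dx+\eta\,d\psi-F\,dt$. Moreover, $\bar F$ is the sum of a function $h(w)$ and of terms of order at least two in $\xi$.

Let $w_s$ be the point where $J=s$ and $\partial h/\partial y_d=0$. It exists for small $s$ because $b_d\ne0$, and the corresponding $\widehat Y$ tends to $I_*$. The Hessian of $h$ at $w_s$ converges to the Schur complement of $B_{d-1}$ in $B|_\Pi$. By (R2), this quadratic form can be written as $cJ^2+b(y+\beta J)^2$, with $b=b_d$ and $c\ne0$.

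\medskip
{\bf 3.} {\it Windows.} Set $\mu=\sqrt{\ve_d}$. The {\it window} at $s$ is the region
$$w=w_s+\mu\widehat w,\qquad\xi=\mu^{3/2}\,\widehat\xi,$$
where $|\widehat\xi|\le1$ and $\widehat w=(\widehat J,\widehat y)$ ranges in a large fixed ball. Below, $C$ denotes exponents bounded by $\nu_{d-1}$ times a constant depending only on $N$. We fix $C_N$ in (R1) so large that all the quantities $\mu^{1/2}s^{-C}$ which occur tend to zero. If $N=2$ there is no variable $\xi$, and (\ref{red}) below follows directly from (\ref{exp}).

In the window, the equations of motion have the form
$$\frac{d\widehat\xi}{dt}=A_s\widehat\xi+O(\mu^{1/2}s^{-C}),\qquad\frac d{dt}(t,x,\widehat w)=\hbox{const}+O(\mu s^{-C}),$$
with error terms measured in $C^r$. By step 2, $\|A_s\|\le s^{-C}$, and the spectrum of $A_s$ is at distance at least $s^C$ from the imaginary axis. By Cauchy's formula, its Green function is bounded by $s^{-C}\exp(-s^C|t|)$.

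Cut off the error terms outside the window. We use the invariant manifold theorem in its Lyapunov--Perron form (see \cite[Chapters 6 and 9]{He}), where the linear part enters only through its Green function. If the latter is bounded by $\gamma^{-1}e^{-\gamma|t|}$, and the error terms are small compared with a fixed power of $\gamma$, it yields a unique bounded invariant graph over the remaining variables. This graph is small in $C^r$ and normally hyperbolic.

We thus obtain a manifold ${\mathcal N}_s$ on which $\widehat\xi=o(1)$. It contains every orbit that stays in the window.

On ${\mathcal N}_s$ we have $\eta\,d\psi=o(\mu^3)$ and $\bar F=h(w)+O(\mu^3s^{-C})$. Discard closed forms, and divide the Poincar\'e--Cartan form by $\mu$. By (\ref{exp}), it becomes
\begin{equation}\label{red}
\widehat w\,dx-\Big[\Omega\widehat J+\mu\Big(\tfrac12c\widehat J^2+\tfrac12b(\widehat y+\beta\widehat J)^2+g\cos\vp+o(1)\Big)\Big]dt+o(\mu^2).
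\end{equation}
Here $\vp$ is the second component of $x$, shifted by a constant, $\Omega\to\alpha$, and $g=-\kappa_d$. By (R3), $bg>0$.

Moser's deformation argument, applied for each $t$, removes the last term modulo an exact form and a multiple of $dt$. It changes both the coordinates and the Hamiltonian by $o(\mu^2)$. For all $s$ below some $s_0$, the flow on ${\mathcal N}_s$ is therefore of the form (\ref{model}).

The reduced family is rich. Indeed, take a function $G$ on ${\mathcal N}_s$, supported inside the window. Extend it so that its Hamiltonian vector field is tangent to ${\mathcal N}_s$. Replacing $F$ by $F+a\mu G$ preserves ${\mathcal N}_s$ and the coordinates just built, and adds $aG$ to the reduced Hamiltonian. The first variation of $F$ is that of $\HH$ divided by $\partial\HH/\partial J'$. By hypothesis it can be made close to $\mu G$, and the first variation of the reduced Hamiltonian depends continuously on it.

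\medskip
{\bf 4.} {\it Joining the windows.} Define $s_{i+1}=s_i-\mu(s_i)$. Then $s_i\to0$. Let $\varpi$ belong to the residual set of Theorem \ref{diff} for each of these countably many windows. In the window at $s_i$, let $\Lambda_i$ be the cylinder, and choose a KAM torus ${\mathcal T}_i$ near $\widehat J=0$.

The coordinates of consecutive windows differ by a translation along the unperturbed cylinder, of length one in $\widehat J$, and by a small error. The orbits of $\Lambda_{i+1}$ near ${\mathcal T}_{i+1}$ are confined by KAM tori. They thus remain close to the unperturbed cylinder of window $i$, and so belong to $\Lambda_i$. Hence $\Lambda_i$ and $\Lambda_{i+1}$ share an invariant neighborhood of ${\mathcal T}_{i+1}$. In window $i$, the set ${\mathcal T}_{i+1}$ is a KAM torus near $\widehat J=-1$.

Let $O$ be any neighborhood of $z=0$, and let $\bar C$ be the closure of its forward orbit. Let $C_i$ be the set of points of ${\mathcal N}_{s_i}$ whose local strong unstable fiber, transverse to ${\mathcal N}_{s_i}$, lies in $\bar C$. (If $N=2$, these fibers are points.) The set $C_i$ is closed and forward invariant in the window. Put $\K_i=\K(C_i)$.

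Take a point of $\Lambda_i$ in the region bounded by KAM tori. The union of the strong fibers over its unstable curve in ${\mathcal N}_{s_i}$ is its full local unstable leaf. This leaf consists of the nearby points whose backward orbits approach the orbit of the given point with exponential rate at least $\frac12\mu\sqrt{bg}$. It does not depend on the window, since the factor $\frac12$ can be replaced by any nearby number. By invariance, the size chosen for local leaves does not affect (\ref{K}). Thus $\K_i$ and $\K_{i+1}$ agree near ${\mathcal T}_{i+1}$.

For large $i$ the whole window lies in $O$, and so ${\mathcal T}_i\subset\K_i$. If ${\mathcal T}_{i+1}\subset\K_{i+1}$, then ${\mathcal T}_{i+1}\subset\K_i$, and Theorem \ref{diff} gives ${\mathcal T}_i\subset\K_i$. By descending induction, ${\mathcal T}_0\subset\bar C$. The torus ${\mathcal T}_0$ does not depend on $O$, and has positive distance from $z=0$. Hence the origin is unstable.
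\endproof

\part{Instability of mechanical systems}

\section{Proofs of the main theorems}

{\bf Proof of Theorem \ref{main2}.} Let ${\mathcal O}$ be a nonempty open set of Hamiltonians as in (a) or (b). If one of them has an eigenvalue off the imaginary axis, or a multiplier off the unit circle, the statement holds with $m=2$.

Otherwise, a small change of the quadratic part makes the spectrum simple. Lemma \ref{dense} then gives $H_*\in{\mathcal O}$ with a graded resonance. The required changes are polynomials in the Floquet coordinates. They belong to our space, because the Floquet matrix and its inverse are holomorphic and bounded on the strip $|{\rm Im}\,t|<\rho$.

Let $\P$ be the closed affine subspace of Hamiltonians having the same Taylor polynomial of degree $m=2\nu_d$ as $H_*$. One may add to them any function $(\sum z_i^2)^mP$, where $P$ is a polynomial in $z$, and a trigonometric polynomial in $t$ in case (a). By Weierstrass' theorem, these functions are dense in $C^r$ on compact sets avoiding $z=0$. The family is thus rich, and Theorem \ref{unst} applies.
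\endproof

{\bf Proof of Theorem \ref{main1}.} {\bf 1.} We work in a given neighborhood of $\bar u$. We may assume that all multipliers lie on the unit circle for every control in it, since otherwise there is nothing to prove. By Proposition \ref{full}, choose a full control $u_1$. All jets are taken at the fixed point of $f_{u_1}$, and the later controls will keep this point fixed. Hamiltonians are written in periodic Darboux charts centered on the periodic motion.

The frequencies modulo integers, and the form $B$, are determined by the $3$-jet of the period map. Since $j_3$ is a submersion, we can make the multipliers simple. By Lemma \ref{dense}, we then find a nearby control $u_2$ satisfying (R1) and (R2). By Proposition \ref{full}(ii), $u_2$ can be taken full.

Let $H_*$ be a small modification of $H^{u_2}$ which also satisfies (R3), and put $m=2\nu_d-1$. Since $j_m$ is a submersion at $u_2$, there is a nearby control $u_3$ whose period map has the same $m$-jet as the period map of $H_*$.

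{\bf 2.} Proposition \ref{full} concerns period maps, while Theorem \ref{unst} concerns Hamiltonians. To pass from one to the other, we include the choice of a Hamiltonian among the parameters.

Let $\P$ be the set of pairs $(u,H)$ near $(u_3,H_*)$ in $C^\infty$, such that $j_m(u)=j_m(u_3)$ and $H-H_*=O(|z|^{m+2})$. It is completely metrizable, hence a Baire space. Let $\Phi_t$ be the flow of $H$, and set
$$\gamma\doteq\Phi_{2\pi}^{-1}\circ f_u={\rm id}+O(|z|^{m+1}).$$
On a fixed small ball, join the identity to $\gamma$ by the symplectic maps $\gamma_\tau$ obtained by linear interpolation of the generating functions. Let $\zeta:[0,2\pi]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $2\pi$. Define $H_{u,H}$ as the Hamiltonian, vanishing at $z=0$, which generates $\Phi_t\circ\gamma_{\zeta(t)}$.

This Hamiltonian is periodic, and its period map is $f_u$. It has the same Taylor polynomial of degree $2\nu_d$ as $H_*$.

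{\bf 3.} We check richness at pairs with $u$ full. These are dense in $\P$, by Proposition \ref{full}(ii). Let $G(t,z)$ be supported in a small ball and vanish near $z=0$. Define $\Phi_t^a$ by requiring that $\Phi^a_t\circ\gamma_{\zeta(t)}$ be the flow of $H_{u,H}+aG$. The Hamiltonian $H^a$ of $\Phi^a_t$ is periodic, and equals $H$ near $z=0$.

The first variation of the period map of $H_{u,H}+aG$ is generated by a function $\bar G$ which vanishes near $0$. Since $u$ is full, there is $v$ with $G_v$ close to $\bar G$, up to a constant. The derivative of $j_m$ along $v$ is then close to zero. Retracting $u+av$ onto the level set of $j_m$, we get controls $u(a)$ whose first variation is still generated by a function close to $\bar G$.

The map $\gamma$ associated with the pair $(u(a),H^a)$ therefore has an arbitrarily small derivative at $a=0$. So the derivative of $H_{u(a),H^a}$ is arbitrarily close to $G$. The same construction applies to several functions $G_i$ at once.

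By Theorem \ref{unst}, the origin is unstable for a dense set of pairs $(u,H)\in\P$. Since instability is a property of the period map $f_u$, the proof is complete.
\endproof

\section{Examples}

{\bf Example 1 (the simple pendulum).} The assumption $N\ge2$ cannot be dropped. For a pendulum with vibrating pivot, suppose that the upright state is elliptic, has no resonance of order $\le4$, and has a nonzero twist coefficient. Then it is stable, by Moser's theorem. These conditions are open with respect to the control, and they hold for suitable vertical vibrations \cite{BM}.

\medskip
{\bf Example 2 (the double pendulum).} We take the system of \cite[Example 3]{BR}. Three unit masses in a vertical plane are joined by two rods of unit length. The position $u=(u^1,u^2)$ of the first mass is the control, with $u^1$ horizontal. The rods form angles $q^1,q^2$ with the upward vertical. Put
$$\delta=q^1-q^2,\qquad x=\cos\delta,\qquad m=\frac1{2-x^2},\qquad{\bf n}=(\sin q^1,\cos q^1)^\dagger.$$
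With $\tau_i=(\cos q^i,-\sin q^i)$, one computes
$$G_1=\begin{pmatrix}2&x\\x&1\end{pmatrix},\qquad G_{12}=\begin{pmatrix}2\tau_1\\ \tau_2\end{pmatrix},\qquad G_2=3\,{\rm Id},\qquad E={\rm Id}+2m\,{\bf n}{\bf n}^\dagger.$$

\begin{prop}\label{double}
The curvature of the double pendulum is generating at every point where $\delta\notin\frac\pi2\Z$.
\end{prop}

{\bf Proof.} The space ${\mathcal E}={\mathcal E}_u$ does not depend on $u$. It contains $m$, and the real and imaginary parts of $me^{2iq^1}$. For functions of $x$ alone,
$$\langle f_1:f_2\rangle=\frac{(3+2x)(1-x^2)}{2-x^2}\,f_1'f_2'.$$
Thus ${\mathcal E}$ contains
$$\psi_2=m-\tfrac12=\tfrac14x^2+O(x^4),\qquad\psi_3=\langle m:m\rangle-\tfrac32\psi_2=\tfrac14x^3+O(x^4).$$
Setting $\psi_{j+1}=\langle\psi_3:\psi_j\rangle$ for $j\ge3$, we obtain elements $\psi_j$ which vanish at $x=0$ to order exactly $j$, for all $j\ge2$.

The analytic vector field $X=\langle m:\cdot\,\rangle$ is complete on $]-1,1[$. Its only zero there is a source at $0$, with exponent $3/4$. Let $\xi$ be a linearizing coordinate on this interval. Let $\nu$ be a distribution with compact support in $]-1,1[\,\setminus\{0\}$, which annihilates all functions of $x$ in ${\mathcal E}$.

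The analytic function $t\mapsto\nu(\psi_j\circ e^{-tX})$ has zero Taylor series at $t=0$, so it vanishes identically. Multiplying by $e^{3jt/4}$ and letting $t\to\infty$, we get $\nu(\xi^j)=0$ for all $j\ge2$. Hence $\nu=0$. By the Hahn--Banach theorem, on a small box $V$ where $\delta\notin\frac\pi2\Z$, the closure $\bar{\mathcal E}$ contains all smooth functions of $\delta$.

We now allow complex coefficients. We have
$$\langle f(\delta):me^{2iq^1}\rangle=f'(\delta)\Big(\frac{dm}{d\delta}\langle\delta:\delta\rangle+2im\langle\delta:q^1\rangle\Big)e^{2iq^1}.$$
The factor in parentheses depends only on $\delta$, and has nonzero real part on $V$. So $\bar{\mathcal E}$ contains all functions $f(\delta)e^{\pm2iq^1}$. Choose $\sigma=q^1+\sigma_0(\delta)$ such that $\langle\delta:\sigma\rangle=0$. Then
$$\langle f(\delta)e^{2i\sigma}:e^{2ik\sigma}\rangle=-4k\,\langle\sigma:\sigma\rangle\,f(\delta)\,e^{2i(k+1)\sigma},$$
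where $\langle\sigma:\sigma\rangle$ is a positive function of $\delta$. By induction and conjugation, $\bar{\mathcal E}$ contains $f(\delta)e^{2ik\sigma}$ for all $f$ and all $k\in\Z$. These functions span a dense subspace of $C^\infty(V)$.
\endproof

\begin{cor}
Let a smooth periodic vertical vibration of the pivot make the upright double pendulum linearly stable, with simple Floquet multipliers. Then there are periodic motions of the pivot in the plane, arbitrarily close to it in $C^\infty$, for which the continuation of the upright state is still linearly stable but is Lyapunov unstable.
\end{cor}

{\bf Proof.} Simple multipliers of modulus one are different from $1$, and remain on the unit circle under perturbation. Add a small nonconstant horizontal component $u^1$ to the vibration. We claim that $\delta$ does not vanish identically along the continued motion.

If $q^1\equiv q^2$, the equations of motion reduce to
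$$3\ddot q^1+2\,\tau_1\cdot{\bf a}=0,\qquad2\ddot q^1+\tau_1\cdot{\bf a}=0,$$
where ${\bf a}=(\ddot u^1,\ddot u^2+{\rm g})$ and ${\rm g}$ is the acceleration of gravity. Hence $q^1$ is constant, and $\tau_1\cdot{\bf a}=0$. Averaging over a period gives $q^1=0$. Then $\ddot u^1=0$, a contradiction.

The motion thus passes through a point with $0<|\delta|<\pi/2$. The result follows from Proposition \ref{double} and Theorem \ref{main1}.
\endproof

\begin{remark}{\rm The same upright state is stabilizable in the sense of \cite{BR}. There is no conflict, because those controls may depend on the initial state and need not be periodic. The corollary shows that a fixed periodic vibration of this kind cannot replace them in a way that withstands small errors.}
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ac} D.~J.~Acheson, A pendulum theorem, {\it Proc. Roy. Soc. London A} {\bf 443} (1993), 239--245.

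\bibitem{Ar1} V.~I.~Arnold, Instability of dynamical systems with several degrees of freedom, {\it Soviet Math. Dokl.} {\bf 5} (1964), 581--585.

\bibitem{Ar2} V.~I.~Arnold, Mathematical problems in classical physics, in {\it Trends and Perspectives in Applied Mathematics}, Springer, 1994.

\bibitem{BM} B.~S.~Bardin and A.~P.~Markeev, On the stability of equilibrium of a pendulum with vertical oscillations of its suspension point, {\it Prikl. Mat. Mekh.} {\bf 59} (1995), 922--929.

\bibitem{Ba} S.~M.~Bates, Toward a precise smoothness hypothesis in Sard's theorem, {\it Proc. Amer. Math. Soc.} {\bf 117} (1993), 279--283.

\bibitem{BT} P.~Berger and D.~Turaev, Generators of groups of Hamiltonian maps, preprint, 2022.

\bibitem{Be} P.~Bernard, The dynamics of pseudographs in convex Hamiltonian systems, {\it J. Amer. Math. Soc.} {\bf 21} (2008), 615--669.

\bibitem{BR} A.~Bressan and F.~Rampazzo, Moving constraints as stabilizing controls in classical mechanics, arXiv:0804.0398.

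\bibitem{BrT} H.~W.~Broer and F.~M.~Tangerman, From a differentiable to a real analytic perturbation theory, applications to the Kupka Smale theorems, {\it Ergodic Theory Dynam. Systems} {\bf 6} (1986), 345--362.

\bibitem{CL} Q.~Chen and R.~de la Llave, Analytic genericity of diffusing orbits in a priori unstable Hamiltonian systems, arXiv:2103.03847.

\bibitem{CY} C.-Q.~Cheng and J.~Yan, Existence of diffusion orbits in a priori unstable Hamiltonian systems, {\it J. Differential Geom.} {\bf 67} (2004), 457--517.

\bibitem{Do} R.~Douady, Stabilit\'e ou instabilit\'e des points fixes elliptiques, {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 21} (1988), 1--46.

\bibitem{El} L.~H.~Eliasson, Biasymptotic solutions of perturbed integrable Hamiltonian systems, {\it Bol. Soc. Brasil. Mat.} {\bf 25} (1994), 57--76.

\bibitem{Fa} B.~Fayad, Lyapunov unstable elliptic equilibria, {\it J. Amer. Math. Soc.} {\bf 36} (2023), 81--106.

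\bibitem{FK} B.~Fayad and R.~Krikorian, Some questions around quasi-periodic dynamics, arXiv:1809.10375.

\bibitem{FPSS} B.~Fayad, J.~Paradela, M.~Saprykina and T.~M.-Seara, On the density of Lyapunov unstable elliptic equilibria, arXiv:2609.03722.

\bibitem{Fe} N.~Fenichel, Persistence and smoothness of invariant manifolds for flows, {\it Indiana Univ. Math. J.} {\bf 21} (1971), 193--226; Asymptotic stability with rate conditions II, {\it ibid.} {\bf 26} (1977), 81--93.

\bibitem{GT} V.~Gelfreich and D.~Turaev, Arnold diffusion in a priori chaotic symplectic maps, {\it Comm. Math. Phys.} {\bf 353} (2017), 507--547.

\bibitem{GLS} M.~Gidea, R.~de la Llave and T.~M.-Seara, A general mechanism of diffusion in Hamiltonian systems: qualitative results, {\it Comm. Pure Appl. Math.} {\bf 73} (2020), 150--209.

\bibitem{GM} M.~Gidea and J.-P.~Marco, Diffusing orbits along chains of cylinders, {\it Discrete Contin. Dyn. Syst.} {\bf 42} (2022).

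\bibitem{He} D.~Henry, {\it Geometric Theory of Semilinear Parabolic Equations}, Lecture Notes in Math. 840, Springer, 1981.

\bibitem{Her} M.~R.~Herman, {\it Sur les courbes invariantes par les diff\'eomorphismes de l'anneau}, Vol.~1, Ast\'erisque 103--104, 1983.

\bibitem{HPS} M.~W.~Hirsch, C.~C.~Pugh and M.~Shub, {\it Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{KMV} V.~Kaloshin, J.~N.~Mather and E.~Valdinoci, Instability of resonant totally elliptic points of symplectic maps in dimension 4, {\it Ast\'erisque} {\bf 297} (2004), 79--116.

\bibitem{Ka} P.~L.~Kapitza, Dynamic stability of a pendulum with a vibrating point of suspension, {\it Zh. Eksp. Teor. Fiz.} {\bf 21} (1951), 588--597.

\bibitem{LS} J.~Leray and J.~Schauder, Topologie et \'equations fonctionnelles, {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 51} (1934), 45--78.

\bibitem{Moe} R.~Moeckel, Generic drift on Cantor sets of annuli, in {\it Celestial Mechanics}, Contemp. Math. 292, Amer. Math. Soc., 2002, 163--171.

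\bibitem{Mo} J.~Moser, On invariant curves of area-preserving mappings of an annulus, {\it Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II} (1962), 1--20.

\bibitem{Ro} R.~C.~Robinson, Generic properties of conservative systems I, II, {\it Amer. J. Math.} {\bf 92} (1970), 562--603, 897--906.

\bibitem{So} E.~D.~Sontag, Universal nonsingular controls, {\it Systems Control Lett.} {\bf 19} (1992), 221--224.

\bibitem{St} A.~Stephenson, On induced stability, {\it Phil. Mag.} {\bf 15} (1908), 233--236.

\end{thebibliography}
\end{document}
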